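\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}
\usepackage[top=35mm,bottom=35mm,left=30mm,right=30mm]{geometry}
\usepackage[colorlinks]{hyperref}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathscr}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\w}{\mathrm{w}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[Exponential stability on flat tori]{Exponential Stability of Typical Small Solutions of Nonlinear Schr\"odinger Equations on Flat Tori}
\author{Claude}
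\date{Autonomous unpublished manuscript}

\begin{abstract}
We study nonlinear Schr\"odinger equations without external parameters on almost every flat torus, in any dimension. For most Gevrey initial data of size $\e$, we prove that the norm and the actions are stable up to time $\exp(\e^{-\beta})$, and that the solution stays exponentially close to a quasi-periodic function. In dimension two and higher only polynomial times were known. The proof continues a rational normal form of fixed order by a quadratic iteration, in which the Gevrey weight is truncated at a level that rises with the accuracy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Small solutions of a Hamiltonian partial differential equation on a compact domain often stay small much longer than the local theory guarantees. The usual proof is by Birkhoff normal form. If the equation contains external parameters, such as a mass or a potential, most of their values make the linear frequencies non-resonant. Data of size $\e$ are then stable for times $\e^{-r}$ in Sobolev spaces of high order \cite{BG06,BFM24}, and for times $\exp(|\ln\e|^{1+b})$ with $0<b<1$ in analytic and Gevrey spaces \cite{FG13,BMP20}. See \cite{FM26,YL26} for recent work on such time scales.

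For a fixed equation, the frequencies have to be moved by the amplitudes of the solution itself. The basic model is
\begin{equation}\label{nls}
\ii u_t=-\Delta u+\varphi(|u|^2)u,\qquad x\in\mb R^d/\ms L,
\end{equation}
where $\ms L$ is a lattice, $\varphi$ is real analytic near the origin, $\varphi(0)=0$ and $\lambda:=\varphi'(0)\neq0$. On the circle, Kuksin and P\"oschel \cite{KP96} used the quartic normal form in this way to construct quasi-periodic solutions. Bambusi \cite{B99} obtained exponential times for data near finite dimensional tori, and Bourgain \cite{Bo00} obtained times $\e^{-r}$ for most data. Bernier, Faou and Gr\'ebert \cite{BFG20} organized the method as a rational normal form and brought in the sextic terms. Liu and Xiang \cite{LX24}, whose paper is our starting point, controlled the denominators with no loss of constants. This carried the method to Gevrey spaces and gave the time $\exp(|\ln\e|^{1+b})$ for every $b<1$. For the Schr\"odinger--Poisson equation on the circle, Bernier, Camps, Gr\'ebert and Wang \cite{BCGW24} reached
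\begin{equation}\label{barrier}
\exp\big(c|\ln\e|^2/\ln|\ln\e|\big),
\end{equation}
which, following Bourgain \cite{Bo04}, is often regarded as the optimal scale for partial differential equations. For $d\geq2$, the best result known to us is that of Bernier and Camps \cite{BC24}. It gives times $\e^{-r}$ for most Sobolev data, on tori satisfying a Diophantine condition.

KAM theory gives stability for all times in other situations. On the circle, \eqref{nls} has infinite dimensional invariant tori \cite{BGR24,BP26}, but their amplitudes decay too fast to be typical. Large sets of almost periodic Gevrey solutions are obtained in \cite{BCGP24}, again on the circle, after adding a convolution potential. We ask whether typical solutions of the fixed equation \eqref{nls}, in any dimension, are stable for the time $\exp(\e^{-\beta})$ of finite dimensional Nekhoroshev theory. Let us explain what stands in the way.

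Put $\psi(a)=\rho|a|^\theta$, so that the action $I_a=|u_a|^2$ of a typical Gevrey datum is roughly $\e^2e^{-2\psi(a)}$. The divisor attached to an integer vector $k$ with $\sum k_a=0$ is
\begin{equation}\label{divisor}
\sum_ak_a|a|^2-\lambda\sum_ak_aI_a+O(I^2).
\end{equation}
If the modes $|a|\leq N$ are kept, there are $N^{O(r)}$ vectors of length $r$, and the measure estimate costs a factor $N^{O(r)}$ in each divisor. Removing one order at a time multiplies these factors and leaves a remainder $N^{Cr^2}\e^r$. Balancing it against the truncation error $e^{-cN^\theta}$ gives \eqref{barrier}.

A quadratic iteration avoids this accumulation. Bourgain \cite{Bo05} ran one in infinitely many variables with external parameters, paying for the divisors at each step with a small part of the Gevrey weight. With inner parameters two things go wrong. First, the linear term in \eqref{divisor} only gives a lower bound of order $\e^2e^{-2\psi(b)}$, where $b$ is the lowest mode of $k$. For short $k$ this costs a fixed part of the weight at every step. Second, to move the divisor with $I_b$ one must differentiate all earlier frequency corrections in $I_b$, and Cauchy's estimate on a Gevrey ball loses the factor $e^{2\psi(b)}$.

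We remove both obstacles with the truncated weights
\begin{equation}\label{psiT}
\psi_T(a)=\frac{p-1}{p}\int_0^T\min\Big\{\Big(\frac{\psi(a)}{t}\Big)^p,1\Big\}\,dt,
\end{equation}
where $p$ is slightly larger than $1$. They satisfy $\psi_T\leq T$, they increase to $\psi$, and their increments are subadditive. When the perturbation has size $e^{-L}$ we work with $T=L/100$. All radii of analyticity then agree up to a small power of the perturbation, so Cauchy's estimates are harmless. Moreover, each vector $k$ that must be eliminated at this stage is of one of two kinds. Either it contains a mode with $\psi(b)\leq 3L/200$, and the quartic term moves its divisor enough. Or its length is bounded independently of $L$, and the sextic term moves its divisor through a bounded mode, as in \cite{BFG20}. Subadditivity recovers estimates in the full Gevrey norm at the end.

This allows $N$ to be a power of $1/\e$. We obtain the stability time $\exp(\e^{-\beta})$ for an open set of data of almost full Gaussian measure, on all the tori of \cite{BC24}; see Theorem \ref{main}. Thus \eqref{barrier} is not a barrier for typical data in any dimension. We do not prove stability for all times; Remark \ref{limit} explains where the argument stops.

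Several ingredients come from elsewhere. The quadratic scheme is of Arnold's type \cite{A63}, and the preliminary averaging follows Neishtadt \cite{N84}. High modes are controlled by Bourgain's cluster decomposition \cite{Bo05b,BM19}, which was applied to normal forms in \cite{BFM24,BC24}. The sextic term is eliminated by the exact weight inequality of \cite{LX24}.

Section \ref{sec2} contains the functional setting and the main theorem, and Section \ref{sec3} proves the properties of this setting. Section \ref{sec4} reduces \eqref{nls} to finitely many modes and states the first small divisor conditions. Section \ref{sec5} constructs the normal form, Section \ref{sec6} estimates the measure, and Section \ref{sec7} proves Theorem \ref{main}. Three elementary lemmas are in the Appendix.

\section{Notations and main results}\label{sec2}
Let $\Lambda=\{a\in\mb R^d\mid a\cdot\ms L\subset2\pi\mb Z\}$, and identify $u=\sum_{a\in\Lambda}u_ae^{\ii a\cdot x}$ with its coefficients. Fix $\rho>0$ and $\theta\in(0,1)$, put $\psi(a)=\rho|a|^\theta$ and $\w_a=e^{\psi(a)}$, and define
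$$\mc G_{\rho,\theta}=\Big\{u\ \Big|\ \|u\|^2:=\sum_{a\in\Lambda}\w_a^2|u_a|^2<\infty\Big\}.$$
The open ball of radius $r$ about the origin is $B_{\rho,\theta}(r)$. We call $\delta:\Lambda\to[0,\infty)$ \emph{subadditive} if $\delta(0)=0$ and $\delta(a\pm b)\leq\delta(a)+\delta(b)$.

We treat $\zeta=\bar z$ as an independent variable, and write $I_a=z_a\zeta_a$, $\pa_a=\pa/\pa I_a$,
$$X_F=(-\ii\pa_\zeta F,\ \ii\pa_zF),\qquad \{F,\chi\}=-\ii\sum_a\big(\pa_{z_a}F\,\pa_{\zeta_a}\chi-\pa_{\zeta_a}F\,\pa_{z_a}\chi\big).$$
The flow $\Phi^t_\chi$ of $X_\chi$ satisfies $\frac{d}{dt}F\circ\Phi_\chi^t=\{F,\chi\}\circ\Phi^t_\chi$.

\subsection{Hamiltonian functions near a set of tori}
Let $S\subset\Lambda$ be finite. For $k\in\mb Z^S$ put $|k|=\sum|k_a|$, and let
$$\mc M=\Big\{k\in\mb Z^S\ \Big|\ \sum k_a=0,\ \sum k_aa=0\Big\}.$$
For positive radii $R=(R_a)_{a\in S}$, put $|(z,\zeta)|_R=\max_a R_a^{-1}\max\{|z_a|,|\zeta_a|\}$. The same symbol denotes the operator norm. When $R=e^{-\psi}$ we write $|\cdot|_*$.

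\begin{definition}
Let $0<s\leq\frac12$ and $G\subset\prod_{a\in S}[0,R_a^2/2]$. Define
\begin{align*}
U(G,s,R)&=\{I\in\mb C^S\mid \exists\,\xi\in G\ \ \forall a\in S:\ |I_a-\xi_a|<sR_a^2\},\\
\D(G,s,R)&=\{(z,\zeta)\mid |(z,\zeta)|_R<1,\ (z_a\zeta_a)_{a\in S}\in U(G,s,R)\}.
\end{align*}
For $F$ holomorphic on $\D=\D(G,s,R)$, put $\|F\|_\D=\sup_\D|X_F|_R$. The \emph{harmonics} of $F$ are
$$[F]_k(z,\zeta)=(2\pi)^{-\#S}\int_{[0,2\pi]^S}F(e^{\ii\vartheta}z,e^{-\ii\vartheta}\zeta)\,e^{-\ii k\cdot\vartheta}\,d\vartheta .$$
We call $F$ a \emph{Hamiltonian} if $\overline{F(z,\zeta)}=F(\bar\zeta,\bar z)$ and $[F]_k=0$ for $k\notin\mc M$.
\end{definition}

We have $F=\sum_k[F]_k$ and $\|[F]_k\|_\D\leq\|F\|_\D$. If $G'\subset G$, $s'\leq s$ and $R'\leq R$, then $\D'=\D(G',s',R')\subset\D$ and
\begin{equation}\label{restrict}
\|F\|_{\D'}\leq\max_a(R_a/R_a')\,\|F\|_\D.
\end{equation}
If $h=h(I)$ and $k\cdot\nabla h$ does not vanish, then
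\begin{equation}\label{homol}
\Big\{h,\frac{\ii[F]_k}{k\cdot\nabla h}\Big\}=-[F]_k .
\end{equation}

\begin{proposition}\label{harm}
Let $F$ be a Hamiltonian on $\D=\D(G,s,R)$, and let $U=U(G,s,R)$.
\begin{enumerate}[(i)]
\item $[F]_0=g(I)$ with $g$ holomorphic on $U$, and $\|g\|_\D=\max_a\sup_U|\pa_ag|$. The number $4\|g\|_\D/(sR_b^2)$ bounds $|\pa_a\pa_bg|$ on $U(G,s/2,R)$. It also bounds $|\pa_ag(\xi)-\pa_ag(\xi')|/|\xi_b-\xi_b'|$ whenever $\xi,\xi'\in G$ differ only in the coordinate $b$.
\item Let $b\in\supp k$, and let $\Omega$ be holomorphic on $U$ with $|\Omega|\geq\gamma$ and $|\pa_a\Omega|\leq\Gamma$ for all $a$. Then
$$\|[F]_k/\Omega\|_\D\leq(\gamma^{-1}+2\Gamma R_b^2\gamma^{-2})\,\|[F]_k\|_\D.$$
\item Let $\delta\geq0$ and $\D'=\D(G,s,Re^{-\delta})$. Then
\begin{equation}\label{decay}
\|[F]_k\|_{\D'}\leq\exp\Big(2\max_S\delta-\sum_a|k_a|\delta(a)\Big)\|[F]_k\|_\D .
\end{equation}
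If $\delta$ is subadditive, then also
\begin{equation}\label{noloss}
\|[F]_k\|_{\D'}\leq\|[F]_k\|_\D.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proposition}\label{lie}
Let $\chi$ be a Hamiltonian on $\D=\D(G,s,R)$ with $\|\chi\|_\D\leq s/10$, and let $\D^-=\D(G,s/2,(1-s)R)$. Then $\Phi=\Phi_\chi^1:\D^-\to\D$ is injective and symplectic, it preserves the real points $\zeta=\bar z$, and
$$|\Phi-\id|_R\leq\|\chi\|_\D,\qquad|d\Phi-\id|_R\leq20\|\chi\|_\D/s.$$
If $h,F,F'$ are Hamiltonians on $\D$ and $\{h,\chi\}=-F'$, then
\begin{equation}\label{step}
(h+F)\circ\Phi=h+F-F'+E,\qquad\|E\|_{\D^-}\leq\frac{60}{s}\|\chi\|_\D\big(\|F\|_\D+\|F'\|_\D\big),
\end{equation}
where $E$ is a Hamiltonian.
\end{proposition}

No constant in these two propositions depends on $S$. The proofs are in Section \ref{sec3}.

\subsection{Nonlinear Schr\"odinger equations on flat tori}
As in \cite{BC24}, we call the torus \emph{admissible} if there are $c,\tau>0$ such that
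\begin{equation}\label{adm}
|a\cdot b|\geq c\,(|a||b|)^{-\tau}\qquad\text{for all }a,b\in\Lambda\setminus\{0\}.
\end{equation}
Let $\mu_g$ be the law of independent centered complex Gaussians $u_a$ with $\mb E|u_a|^2=\w_a^{-2}\langle a\rangle^{-2d}$, where $\langle a\rangle^2=1+|a|^2$. It is carried by $\mc G_{\rho,\theta}$ and gives positive mass to the unit ball. Let $\mu$ be $\mu_g$ conditioned on that ball. This is the $d$-dimensional counterpart of the measure in \cite{LX24}.

\begin{theorem}\label{main}
Let $d\geq1$, let the torus be admissible, and fix $\rho>0$, $\theta\in(0,1)$ and $\varphi$ as in \eqref{nls}. There exist $\beta=\beta(d,\tau,\theta)>0$ and $\e_0>0$ with the following property. For every $0<\e\leq\e_0$ there is an open set $\mc V_\e\subset B_{\rho,\theta}(\e)$ with
\begin{equation}\label{mainmeas}
\mu(\e u\in\mc V_\e)\geq1-\e^\beta
\end{equation}
such that every solution of \eqref{nls} with $u(0)\in\mc V_\e$ exists in $\mc G_{\rho,\theta}$ for
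$$|t|\leq\exp(\e^{-\beta})$$
and satisfies, for these times,
\begin{equation}\label{mainstab}
\|u(t)\|\leq2\e,\qquad\sum_{a\in\Lambda}e^{2\rho|a|^\theta}\big||u_a(t)|^2-|u_a(0)|^2\big|\leq\e^{2+\beta}.
\end{equation}
Moreover, there is a quasi-periodic function $u^{\rm qp}:\mb R\to\mc G_{\rho,\theta}$, depending on $u(0)$, such that for the same times
\begin{equation}\label{mainqp}
\|u(t)-u^{\rm qp}(t)\|_{L^\infty}\leq\exp(-\e^{-\beta}).
\end{equation}
\end{theorem}

\begin{remark}
There is no loss of regularity in \eqref{mainstab}, and no sign or subcriticality condition on $\varphi$. For energy supercritical equations, such as the cubic one with $d\geq5$, the bound on the lifespan already appears to be new. The theorem concerns typical data. It does not decide whether \eqref{barrier} is optimal for all data in a ball when the linear frequencies are non-resonant.
\end{remark}

\begin{remark}
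In a basis of $\Lambda$, the product $a\cdot b$ is a nonzero integer linear form in the entries of the Gram matrix. By the Borel--Cantelli lemma, almost every flat torus is admissible with any $\tau>d$. By Liouville's inequality, so is the torus with Gram matrix $\left(\begin{smallmatrix}\sqrt2&1\\1&\sqrt3\end{smallmatrix}\right)$. Every circle is admissible. Rectangular tori with $d\geq2$ are not, since they have nontrivial quartic resonances. On the square torus such resonances drive growth of Sobolev norms \cite{CKSTT10}, and unbounded orbits exist \cite{C26}.
\end{remark}

\begin{remark}\label{limit}
Let $d\geq2$ and fix $b\in\Lambda\setminus\{0\}$. Dirichlet's principle gives $a\neq0$ with $|a|=O(N)$ and $|a\cdot b|=O(N^{1-d})$. Hence, once $N\gg\e^{-2/(d-1)}$, some non-integrable quartic terms have linear frequency below $\e^2$ and cannot be averaged out by our method. This confines the proof to polynomial $N$, and so to exponential times. We do not know whether typical solutions in dimension $d\geq2$ are stable forever.
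\end{remark}

\section{Proof of the properties of Hamiltonian functions}\label{sec3}
\subsection{Proof of Proposition \ref{harm}}
(i) For $I\in U$ we have $|I_a|<R_a^2$. On the connected set $|I_a|/R_a<|z_a|<R_a$, the function $z\mapsto[F]_0(z,I/z)$ is holomorphic and rotation invariant, hence constant. Call its value $g(I)$. Then $g$ is holomorphic and, by continuity, $[F]_0=g(I)$ on $\D$. The components of $X_g$ are $-\ii z_a\pa_ag$ and $\ii\zeta_a\pa_ag$, and letting $|z_a|\to R_a$ gives the formula for the norm. Cauchy's estimate bounds $\pa_a\pa_bg$. It also bounds the difference quotient when $|\xi_b-\xi'_b|<sR_b^2/2$. Otherwise we use $|\pa_ag|\leq\|g\|_\D$.

(ii) The identity $k_b[F]_k=(z_b\pa_{z_b}-\zeta_b\pa_{\zeta_b})[F]_k$ gives $|[F]_k|\leq2R_b^2\|[F]_k\|_\D$. It remains to note that
$$X_{[F]_k/\Omega}=\Omega^{-1}X_{[F]_k}-\Omega^{-2}[F]_kX_\Omega,\qquad|X_\Omega|_R\leq\Gamma.$$

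(iii) Let $f=\pa_{z_a}[F]_k$ or $f=\pa_{\zeta_a}[F]_k$. Then
$$f(e^{\ii\vartheta}z,e^{-\ii\vartheta}\zeta)=e^{\ii k'\cdot\vartheta}f(z,\zeta),$$
where $k'$ differs from $k$ by one unit in the coordinate $a$. If $(z,\zeta)\in\D'$, the point on the left stays in $\D$ for $|\operatorname{Im}\vartheta_b|\leq\delta(b)$, because its actions do not change. The identity extends to these $\vartheta$, so on $\D'$
$$\frac{|f|}{R_ae^{-\delta(a)}}\leq\exp\Big(\delta(a)-\sum_b|k_b'|\delta(b)\Big)\|[F]_k\|_\D.$$
This gives \eqref{decay}. For $k\in\mc M$ we have $\sum k'_bb=\pm a$. If $\delta$ is subadditive, the exponent is therefore nonpositive, which gives \eqref{noloss}.\qed

\subsection{Proof of Proposition \ref{lie}}
A displacement of $|\cdot|_R$-length $s/5$ from a point of $\D^-$ changes $I_a$ by at most $2sR_a^2/5$, and so stays in $\D$. Hence $\Phi^t_\chi$ is defined on $\D^-$ for $|t|\leq1$, and it moves points by at most $\|\chi\|_\D\leq s/10$. Within distance $s/10$ of $\D^-$, Cauchy's estimate gives $|dX_F|_R\leq10\|F\|_\D/s$, and likewise for $\chi$ and $F'$. By Gronwall's inequality, $|(d\Phi_\chi^t)^{\pm1}-\id|_R\leq20\|\chi\|_\D/s$. Since $X_{F\circ\Phi^t_\chi}=(d\Phi_\chi^t)^{-1}X_F\circ\Phi^t_\chi$, we get
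$$\|F\circ\Phi_\chi^t-F\|_{\D^-}\leq60\|\chi\|_\D\|F\|_\D/s.$$
Now \eqref{step} holds with $E=F\circ\Phi-F-\int_0^1(F'\circ\Phi^t_\chi-F')\,dt$. The flow commutes with $(z,\zeta)\mapsto(\bar\zeta,\bar z)$ and with the rotations by angles $\vartheta_a=c+a\cdot x$. So it preserves real points, and $E$ is a Hamiltonian.\qed

\section{Resonant normal form and small divisor conditions}\label{sec4}
We first fix the constants. Put $\sigma=1/100$, and choose $p\in(1,2)$ and integers $A,Q$ such that
\begin{equation}\label{const}
p\theta\leq1,\quad p\Big(1-\frac{\theta}{2d}\Big)<1,\quad(\sigma A)^{p-1}\geq\frac1\sigma,\quad Q\geq\frac{24A}{\sigma}+\frac{2p}{\sigma(p-1)}.
\end{equation}
They depend only on $d,\theta$, and $\sigma A\geq100$. For a small $\alpha>0$ put
$$\ell=|\ln\e|,\qquad N=\lceil\e^{-\alpha}\rceil,\qquad\kappa=N^{-2\tau-1}.$$
From now on $\e$ is small in terms of all fixed data, including $\alpha$. We write $X\preceq Y$ if $X\leq N^CY$, where the \emph{exponent} $C$ depends only on $d,\tau,\theta$. Finitely many such exponents occur. We choose $\alpha=\alpha(d,\tau,\theta)$ last, so that each $N^C$ is below the fixed negative powers of $\e$ with which it is compared. Multiplicative constants $C,c$ may depend on all the data except $\e$.

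\subsection{Resonant normal form}
Consider real formal series $F=\sum_{n\geq2}F_{2n}$ with
\begin{equation}\label{series}
F_{2n}=\sum_{a_1+\dots+a_n=b_1+\dots+b_n}c_{\boldsymbol a,\boldsymbol b}\,z_{a_1}\cdots z_{a_n}\bar z_{b_1}\cdots\bar z_{b_n},\qquad|F_{2n}|:=\sup|c_{\boldsymbol a,\boldsymbol b}|,
\end{equation}
where the coefficients are symmetric in $\boldsymbol a$ and in $\boldsymbol b$. The \emph{frequency} of a monomial is $\sum|a_i|^2-\sum|b_i|^2$. The monomial is \emph{resonant} if its frequency has modulus less than $\kappa$. Let $\Pi$ keep the resonant monomials, and let $\Pi^\perp=\id-\Pi$. Equation \eqref{nls} has the Hamiltonian $H=H_0+P$, where $H_0=\sum|a|^2I_a$ and all coefficients of $P_{2n}$ equal $\varphi^{(n-1)}(0)/n!$.

\begin{theorem}\label{rnf}
There is a real analytic symplectic map $\phi^{(1)}$, defined with its inverse on the balls of radius $\sqrt\e$ in $\mc G_{\rho,\theta}$ and in $\ell^1(\Lambda)$, such that in both norms
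\begin{equation}\label{phi1}
\|(\phi^{(1)})^{\pm1}(z)-z\|\preceq\|z\|^3,\qquad\|d(\phi^{(1)})^{\pm1}(z)-\id\|\preceq\|z\|^2,
\end{equation}
and $H\circ\phi^{(1)}=H_0+Y+\ms R$, where
\begin{enumerate}[(i)]
\item $Y=\Pi Y$, $|Y_{2n}|\leq K^{n-1}$ and $|\ms R_{2n}|\leq2^{-N}K^{n-1}$, with $K\preceq1$;
\item $Y_4=\Pi P_4$, and for $a\neq b$ the coefficient of $I_b^2I_a$ in $Y_6$ is
\begin{equation}\label{sextic}
\frac32\varphi''(0)-\frac{\lambda^2}{2|a-b|^2}.
\end{equation}
\end{enumerate}
\end{theorem}
\begin{proof}
In a Poisson bracket the contracted index is determined by the other indices. Hence $|\{F_{2n},\chi_{2m}\}|\leq2nm|F_{2n}||\chi_{2m}|$. Put $|F|_x=\sum n|F_{2n}|x^{n-1}$. Since $(n+1)q^n\leq(1-q)^{-1}$ for $0<q<1$,
\begin{equation}\label{bracket}
|\{F,\chi\}|_{x'}\leq2(1-x'/x)^{-1}|F|_x|\chi|_x\qquad(x'<x).
\end{equation}
Let $x_0=c\kappa/N$, $x_i=x_0(1-\frac{i}{2N})$ and $e_0=|P|_{x_0}\leq Cx_0$. Choose $c$ so that $4eNe_0/\kappa\leq1/20$. We claim that after $i\leq N$ transformations the Hamiltonian is $H_0+Y^i+\ms R^i$, with $Y^i$ resonant and
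$$|Y^i|_{x_i}\leq2(1-2^{-i})e_0,\qquad|\ms R^i|_{x_i}\leq2^{-i}e_0.$$
Start with $Y^0=0$ and $\ms R^0=P$. Dividing by the frequencies, solve $\{H_0,\chi^i\}=-\Pi^\perp\ms R^i$ with $|\chi^i|_{x_i}\leq2^{-i}e_0/\kappa$. With $\mathrm{ad}=\{\cdot,\chi^i\}$, the Lie series gives $Y^{i+1}=Y^i+\Pi\ms R^i$ and
$$\ms R^{i+1}=\sum_{m\geq1}\frac{\mathrm{ad}^m(Y^i+\ms R^i)}{m!}-\sum_{m\geq1}\frac{\mathrm{ad}^m\Pi^\perp\ms R^i}{(m+1)!}.$$
Applying \eqref{bracket} on $m$ equal subintervals of $[x_{i+1},x_i]$, we find
$$\frac1{m!}|\mathrm{ad}^mF|_{x_{i+1}}\leq\big(4eN|\chi^i|_{x_i}\big)^m|F|_{x_i}\leq(2^{-i}/20)^m|F|_{x_i}.$$
This proves the claim. Take $Y=Y^N$, $\ms R=\ms R^N$ and $K=2/x_0$.

We have $\sum_i|\chi^i_{2n}|\leq K^{n-1}$. By Lemma \ref{alg}, for $r\leq2\sqrt\e$ the suprema of $X_{\chi^i}$ and $dX_{\chi^i}$ on the ball of radius $r$ have sums at most $CKr^3$ and $CKr^2$, in both spaces. So the composition $\phi^{(1)}$ of the time-one maps exists and satisfies \eqref{phi1}. The Lie series represent the compositions, since their Taylor remainders tend to zero by the bound above. Here we use that $H_0$ is a continuous quadratic form on $\mc G_{\rho,\theta}$.

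The series $\ms R^1$ and $\ms R^2$ start at degrees $6$ and $8$. Hence $Y_4=\Pi P_4$ and
$$Y_6=\Pi\big(P_6+\{\Pi P_4+\tfrac12\Pi^\perp P_4,\chi^0_4\}\big).$$
The coefficient of $I_b^2I_a$ in $P_6$ is $9\varphi''(0)/6$. Suppose that $I_b^2I_a$ arises from quartic monomials $m,m'$ by contracting an index $a'$, where $m'$ occurs in $\chi_4^0$. Then $mm'=I_b^2I_aI_{a'}$, so $m$ and $m'$ have opposite frequencies, and both are non-resonant. A non-resonant quartic monomial has no factor $z_j\bar z_j$. Therefore $m'=\bar m$, and up to conjugation $m=z_b^2\bar z_a\bar z_{a'}$ with $a'=2b-a$. This monomial has coefficient $\lambda$ in $P_4$ and frequency $\omega=-2|a-b|^2$. Its contribution is
$$\frac12\Big\{\lambda(m+\bar m),\frac{\ii\lambda}{\omega}(m-\bar m)\Big\}=\frac{\lambda^2}{\omega}\big(I_b^2I_a+I_b^2I_{a'}-4I_aI_{a'}I_b\big),$$
which gives \eqref{sextic}.
\end{proof}

A solution of \eqref{nls} that is continuous in $\mc G_{\rho,\theta}$ is $C^1$ in $\ell^1(\Lambda)$. By the chain rule, $(\phi^{(1)})^{-1}$ maps small solutions to solutions of the system with Hamiltonian $H\circ\phi^{(1)}$.

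\subsection{Separation of the high modes}
Let $C_d$ be the exponent in Lemma \ref{chain}, and put
$$M=N^{1/(8C_d+8)},\qquad L_*=M^{\theta/2}.$$
Link $a,b\in\Lambda$ if $|a-b|\leq M^4$ and $||a|^2-|b|^2|\leq M^4$. Call the connected components \emph{clusters}. By Lemma \ref{chain}, $||a|^2-|b|^2|\leq N^{1/2}$ inside a cluster. From now on $S$ is the union of the clusters that meet $\{|a|\leq N\}$. Thus $S\subset\{|a|\leq2N\}$ and $D:=\#S\preceq1$.

For $a\notin S$, let $\tilde\w_a$ be the minimum of $\w$ on the cluster of $a$. Then $\tilde \w_a^2\leq\w_a^2\leq2\tilde\w_a^2$. Write $z=z_S+z_{S^c}$, and define
$$\mc N(z)=\sum_{a\notin S}\tilde\w_a^2|z_a|^2,\qquad H^S(v)=\e^{-2}(H_0+Y)(\e v)\quad(v\in\mb C^S).$$

\begin{lemma}\label{split}
Let $z(t)$ solve the system with Hamiltonian $H\circ\phi^{(1)}$, with $\|z(t)\|\leq3\e$. Then $v=z_S/\e$ satisfies $\dot v=X_{H^S}(v)+f(t)$ with $f$ continuous, and
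$$|f(t)|_*\leq e^{-L_*},\qquad\Big|\frac{d}{dt}\mc N(z(t))\Big|\leq\e^2e^{-L_*}.$$
\end{lemma}
\begin{proof}
Consider the monomials of $Y$ that have an index outside $S$. Let $Y'$ collect those of degree greater than $2M$, and those with at least three indices of modulus greater than $M$. Let $Y''$ collect the others. By Theorem \ref{rnf}(i) and Lemma \ref{alg},
$$\|X_{Y'+\ms R}(z)\|\leq C\e\big(e^{-cM^\theta}+e^{-M}+2^{-N}\big)\leq\tfrac1{10}\e e^{-L_*}.$$

In a monomial of $Y''$, all indices except the two largest, $a$ and $b$, have modulus at most $M$. If $a$ and $b$ both belonged to factors $z$, or both to factors $\bar z$, the frequency would have modulus at least $N^2-2M^3$. So the monomial contains $z_a\bar z_b$ or its conjugate, with $|a-b|\leq2M^2$ and $||a|^2-|b|^2|\leq2M^3+1$. Thus $a$ and $b$ lie in the same cluster, which is outside $S$. It follows that $\{\mc N,Y''\}=0$. It also follows that every term in the $S$-components of $X_{Y''}$ has two factors with index of modulus greater than $M$. By Lemma \ref{alg}, these components have norm at most $\frac1{10}\e e^{-L_*}$. Both estimates follow.
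\end{proof}

The frequency of a quartic monomial is $2(a_1-b_1)\cdot(a_1-b_2)$. If its indices lie in $S$, then by \eqref{adm} it is resonant only when it is a product of two actions. Hence
\begin{equation}\label{HS}
H^S=h_*(I)+\e^4K_6+\sum_{n\geq4}\e^{2n-2}Y_{2n},\qquad h_*=H_0+\e^2Z_4+\e^4Z_6,
\end{equation}
with all indices in $S$. Here $Z_4=\lambda(\sum I_a)^2-\frac\lambda2\sum I_a^2$, $Z_6=[Y_6]_0$ and $K_6=Y_6-Z_6$. For the same reason, no monomial of $K_6$ has a factor $I_a$.

\subsection{Small divisor conditions}
For $k\in\mc M\setminus\{0\}$ put
\begin{equation}\label{Omega}
\Omega_k(I)=k\cdot\nabla h_*=\sum k_a|a|^2-\lambda\e^2\,k\cdot I+\e^4\,k\cdot\nabla Z_6(I),
\end{equation}
$$m_a=\max\{\w_a^{-2},\e^2\},\qquad m(k)=\max_{a\in\supp k}m_a .$$
Call $k$ \emph{short} if $|k|\leq Q$. The number of short vectors is $\preceq1$. For short $k$, Lemma \ref{interp} and \eqref{sextic} provide $b=b(k)\in S\setminus\supp k$, with $|b|\leq C$, such that
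\begin{equation}\label{twist6}
\pa_b^2\Omega_k=-\lambda^2\e^4\sum_a\frac{k_a}{|a-b|^2},\qquad\e^4\preceq|\pa_b^2\Omega_k|.
\end{equation}
The term with $\varphi''(0)$ has dropped out because $\sum k_a=0$.

Let $\mc A=\prod_{a\in S}(0,4\w_a^{-2})$. Let $G_0$ be the open set of $\xi\in\mc A$ such that, for every short $k$,
\begin{equation}\label{G0}
|\pa_{b(k)}\Omega_k(\xi)|>\e^{4+\sigma/2},\qquad|\Omega_k(\xi)|>\e^{2+\sigma}m(k).
\end{equation}
The second condition persists on a complex neighborhood. To state this, put
$$\psi_*=(1-\sigma)\min\{\psi,\ell\},$$
which is subadditive.

\begin{lemma}\label{stable}
Let $\eta\in\{\psi,\psi_*\}$, let $R=\varrho e^{-\eta}$ with $4\leq\varrho\leq\e^{-\sigma}$, and let $s\leq\e^{10\sigma}$. Then
\begin{equation}\label{Rm}
R_a^2\leq\e^{-4\sigma}m_a.
\end{equation}
For every short $k$ and every Hamiltonian $F$ on $\D=\D(G_0,s,R)$,
\begin{equation}\label{divide}
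\|[F]_k/\Omega_k\|_\D\preceq\e^{-2-6\sigma}m(k)^{-1}\|[F]_k\|_\D.
\end{equation}
\end{lemma}
\begin{proof}
We have $\eta\geq\min\{\psi,\ell\}-\sigma\ell$, which gives \eqref{Rm}. Let $|I_a-\xi_a|<sR_a^2$ for all $a$, with $\xi\in G_0$. Since $|I_a|\leq\e^{-2\sigma}$ and $m(k)\geq\e^2$, \eqref{Omega} gives $|\pa_a\Omega_k(I)|\preceq\e^2$ and
$$|\Omega_k(I)-\Omega_k(\xi)|\preceq s\e^{-4\sigma}\big(\e^2m(k)+\e^4\big)\preceq\e^{2+6\sigma}m(k).$$
Thus $|\Omega_k(I)|\geq\frac12\e^{2+\sigma}m(k)$. Apply Proposition \ref{harm}(ii) and \eqref{Rm}.
\end{proof}

\section{Rational normal form and quadratic iteration}\label{sec5}
\subsection{Elimination up to a fixed order}
\begin{theorem}\label{fixed}
Let $\D^\eta=\D(G_0,\e^{11\sigma},16e^{-\eta})$. There is a composition $\phi^{(2)}$ of time-one Hamiltonian flows, defined on $\D^{\psi_*}$, such that
$$H^S\circ\phi^{(2)}=h_*(I)+g(I)+F,\qquad\|g\|_{\D^{\psi_*}}\leq2\e^{11/2},\qquad\|F\|_{\D^{\psi_*}}\leq\e^{2A}.$$
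On $\D^\psi$ we have $|\phi^{(2)}-\id|_*\leq\e^{5/4}$ and $|d\phi^{(2)}-\id|_*\leq\e^{5/4}$.
\end{theorem}
\begin{proof}
We make the construction for both $\eta=\psi_*$ and $\eta=\psi$. The formulas are the same and the domains for $\psi$ are smaller, so the second construction is a restriction of the first. For $0\leq i\leq2A$ put
$$q=\e^{\sigma/(4A)},\qquad \D^{(i)}=\D\big(G_0,\ 2^{-i}\e^{10\sigma},\ q^i\e^{-\sigma}e^{-\eta}\big),$$
and write $\|\cdot\|_{(i)}$ for the norm on $\D^{(i)}$. By momentum conservation and subadditivity of $\eta$, a monomial of degree $2n$ has norm at most $n\e^{-\sigma(2n-2)}$ on $\D^{(0)}$. Hence
$$\|\e^4K_6\|_{(0)}\preceq\e^{4-4\sigma},\qquad\Big\|\sum_{n\geq4}\e^{2n-2}Y_{2n}\Big\|_{(0)}\preceq\e^{6-6\sigma}.$$

\emph{The sextic term.} Take a monomial $z_{a_1}z_{a_2}z_{a_3}\zeta_{b_1}\zeta_{b_2}\zeta_{b_3}$ of $[K_6]_k$. All six indices belong to $\supp k$. Resonance gives $|a_1|\leq|b_1|+|b_2|+|b_3|+1$, and so $\eta(a_1)\leq\sum\eta(b_i)+\rho$. By \eqref{Rm}, the radii of $\D^{(0)}$ satisfy
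$$R_{a_2}R_{a_3}\frac{R_{b_1}R_{b_2}R_{b_3}}{R_{a_1}}\leq e^\rho\e^{-6\sigma}m(k).$$
The same bound holds with any of the six indices in the role of $a_1$. Therefore $\|[K_6]_k\|_{(0)}\preceq\e^{-6\sigma}m(k)$. This is the exact control of \cite{LX24}: the factor $m(k)$ cancels the one in \eqref{divide}. So
$$\chi=\sum_k\frac{\ii\e^4[K_6]_k}{\Omega_k}\quad\text{satisfies}\quad\|\chi\|_{(0)}\preceq\e^{2-12\sigma},\quad\{h_*,\chi\}=-\e^4K_6.$$
By \eqref{step} and \eqref{restrict}, $H^S\circ\Phi^1_\chi=h_*+F^1$ with $\|F^1\|_{(1)}\preceq\e^{6-27\sigma}$.

\emph{The following orders.} We claim that after $i$ steps, $1\leq i\leq2A$, the Hamiltonian is $h_*+g^i(I)+F^i$ on $\D^{(i)}$, with
$$\|F^i\|_{(i)}\leq\e^{9/2+i},\qquad\|g^i\|_{(i)}\leq\sum_{1\leq j<i}\e^{9/2+j}.$$
This holds for $i=1$ with $g^1=0$. Given step $i$, put
$$F'=\sum_{k\text{ short}}[F^i]_k,\qquad\chi=\sum_{k\text{ short}}\frac{\ii[F^i]_k}{\Omega_k},\qquad g^{i+1}=g^i+[F^i]_0.$$
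The bound on $g^{i+1}$ follows from Proposition \ref{harm}(i). We have $\|F'\|_{(i)}\preceq\|F^i\|_{(i)}$, and \eqref{divide} gives $\|\chi\|_{(i)}\preceq\e^{-4-6\sigma}\|F^i\|_{(i)}$. Apply \eqref{step} with $h=h_*$ and $F=g^i+F^i$. We get $F^{i+1}=E+\sum_{|k|>Q}[F^i]_k$, where
$$\|E\|_{(i+1)}\preceq\e^{3/2-17\sigma}\|F^i\|_{(i)}.$$
There are at most $(2D)^n\leq q^{-n/2}$ vectors with $|k|=n$. By \eqref{decay} with the constant $\delta=|\ln q|$, and by \eqref{const},
$$\sum_{|k|>Q}\|[F^i]_k\|_{(i+1)}\leq\sum_{n>Q}q^{n/2-2}\|F^i\|_{(i)}\leq\e^2\|F^i\|_{(i)}.$$
This proves the claim.

Restricting $g^{2A}$ and $F^{2A}$ to $\D^{\psi_*}$ gives the normal form. Each of the $2A$ generators has norm $\preceq\e^{3/2-6\sigma}$. Proposition \ref{lie}, used with $\eta=\psi$, then gives the bounds on $\phi^{(2)}$.
\end{proof}

\subsection{Truncated weights}
Define $\psi_T$ by \eqref{psiT}. Since $p\theta\leq1$, the integrand is subadditive in $a$. Direct integration gives $\psi_\infty=\psi$ and
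$$\psi_T(a)=\psi(a)\Big(1-\frac1p\Big(\frac{\psi(a)}{T}\Big)^{p-1}\Big)\qquad\text{if }\psi(a)\leq T.$$
For $j\geq0$ put
$$L_j=(3/2)^jA\ell,\quad\eta_j=\psi_{\sigma L_j},\quad\delta_j=\eta_{j+1}-\eta_j,\quad W_j(k)=\sum_a|k_a|\delta_j(a).$$
By \eqref{const}, $\eta_0\geq(1-\sigma)\psi$ where $\psi\leq\ell$. Also $\eta_0$ is nondecreasing in $|a|$. Thus
\begin{equation}\label{eta}
\psi_*\leq\eta_j\leq\min\{\psi,\sigma L_j\},\quad0\leq\delta_j\leq\sigma L_j/2,\quad\psi-\eta_j\text{ is subadditive}.
\end{equation}
At step $j$ we shall eliminate the harmonics in
$$\mc K_j=\{k\in\mc M\setminus\{0\}\mid W_j(k)\leq L_j\}.$$

\begin{lemma}\label{count}
Write $L=L_j$ and $W=W_j$. Then
\begin{equation}\label{sums}
\sum_{k\in\mc M}e^{-\sigma W(k)/2}\leq e^{\sigma L/2},\quad\#\mc K_j\leq e^{\sigma L},\quad\sum_{k\in\mc M,\,W(k)>L}e^{-W(k)}\leq e^{(\sigma-1)L}.
\end{equation}
Every $k\in\mc K_j$ satisfies $|k|\leq L^2$. It is either short, or its support contains a mode $b$ with $\psi(b)\leq3\sigma L/2$.
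\end{lemma}
\begin{proof}
Put $c_*=\sigma(p-1)/(2p)$. From \eqref{psiT},
$$\delta_j(a)\geq c_*L\min\{(\psi(a)/L)^p,1\},\qquad\delta_j(a)=c_*L\quad\text{if }\psi(a)\geq3\sigma L/2.$$
In particular $\delta_j(a)\geq cL^{1-p}$ for $a\neq0$. Since $k_0=-\sum_{a\neq0}k_a$, every $k\in\mc K_j$ has $|k|\leq CL^p\leq L^2$. If all its modes have $\psi>3\sigma L/2$, then $|k|\leq1/c_*\leq Q$.

As $k_0$ is determined by the other coordinates, the first sum in \eqref{sums} is at most
$$\prod_{a\in S\setminus\{0\}}\Big(1+\frac{2}{e^{\sigma\delta_j(a)/2}-1}\Big).$$
We split the modes into three groups, recalling that $L\geq A\ell$ is large.
\begin{itemize}
\item At most $CL^{1/2}$ modes have $\psi\leq L^{\theta/(2d)}$. Each contributes a factor at most $L$.
\item At most $CL^{d/\theta}$ modes have $L^{\theta/(2d)}<\psi\leq L$. For them $\delta_j\geq c_*L^{1-p(1-\theta/(2d))}$, and the exponent is positive by \eqref{const}. Their product is at most $2$.
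\item The remaining modes, at most $D\preceq1$ in number, have $e^{-\sigma\delta_j/2}\leq\e^{c_*\sigma A/2}$. Their product is at most $2$.
\end{itemize}
The total is at most $4\exp(CL^{1/2}\ln L)\leq e^{\sigma L/2}$. The other two bounds in \eqref{sums} follow from the first.
\end{proof}

\subsection{Elimination up to an exponentially small remainder}
Let $J$ be the largest integer with $L_J\leq L_*$. It exists because $L_0=A\ell$, while $L_*$ is at least a power of $1/\e$. Put $s_j=e^{-8\sigma L_j}$.

\begin{theorem}\label{kam}
There are open sets $G_0\supset G_1\supset\dots\supset G_J$ and real analytic functions $h_j$ on $G_j$ with the following properties.
\begin{enumerate}[(i)]
\item For $j<J$,
\begin{equation}\label{Gj}
G_{j+1}=\{\xi\in G_j\mid|k\cdot\nabla h_j(\xi)|>e^{-6\sigma L_j}\text{ for all }k\in\mc K_j\}.
\end{equation}
\item If $\xi,\xi'\in G_j$ differ only in the coordinate $b$, then for all $a$
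\begin{equation}\label{lip}
|\pa_a(h_j-h_*)(\xi)-\pa_a(h_j-h_*)(\xi')|\leq\e^5m_b^{-1}|\xi_b-\xi'_b|.
\end{equation}
\item There is an injective holomorphic symplectic map $\Psi$ on $\D(G_J,s_J,8e^{-\psi})$ that preserves real points. The function $h_J(I)$ extends to this domain, and there $H^S\circ\Psi=h_J(I)+F$ with
$$|\Psi-\id|_*\leq\e,\quad|d\Psi-\id|_*\leq\e,\quad|X_F|_*\leq s_J^{10},\quad|\pa_a\pa_bh_J|\leq1.$$
\end{enumerate}
\end{theorem}
\begin{proof}
Let $r_0=16$ and $r_{j+1}=(1-s_j)r_j$, so that $r_j\geq8$. Put
$$\D_j=\D(G_j,s_j,r_je^{-\eta_j}),\qquad\D_j^*=\D(G_j,s_j,r_je^{-\psi})\subset\D_j.$$
We construct Hamiltonians $h_j(I)+F_j$ on $\D_j$ such that
\begin{equation}\label{induct}
h_j=h_*+g+\sum_{i<j}[F_i]_0,\qquad\|F_j\|_{\D_j}\leq e^{-L_j}.
\end{equation}
By \eqref{eta}, $\D_0\subset\D^{\psi_*}$, and the restriction costs at most $e^{\sigma L_0}=\e^{-\sigma A}$. So Theorem \ref{fixed} gives \eqref{induct} for $j=0$. Assume \eqref{induct} up to $j$, and write $L=L_j$.

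\emph{The frequencies.} We apply Proposition \ref{harm}(i) to each term of $h_j-h_*$ on its own domain. For $g$ we have $R_b^2\geq m_b$, and the resulting bound is at most $8\e^{11/2-11\sigma}/m_b$. For $[F_i]_0$ we have $R_b^2\geq e^{-2\sigma L_i}$ for every $b$, and the bound is at most $4e^{(10\sigma-1)L_i}$. The sum of these bounds is at most $\e^5/m_b$. This proves \eqref{lip}. Since $m_b\geq\e^2$ and $|\pa_a\pa_bh_*|\preceq\e^2$, it also gives $|\pa_a\pa_bh_j|\leq1$ on $\D_j$.

\emph{The generator.} Suppose $j<J$. Define $G_{j+1}$ by \eqref{Gj}, and let $\D=\D(G_{j+1},s_j,r_je^{-\eta_j})$. For $k\in\mc K_j$, the function $\Omega=k\cdot\nabla h_j$ satisfies $|\pa_a\Omega|\leq L^2$. As $D\leq e^{\sigma L}$, we have on $\D$
$$|\Omega|\geq e^{-6\sigma L}-256DL^2s_j\geq\tfrac12e^{-6\sigma L}.$$
Put
$$F'=\sum_{k\in\mc K_j}[F_j]_k,\qquad\chi_j=\sum_{k\in\mc K_j}\frac{\ii[F_j]_k}{k\cdot\nabla h_j}.$$
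By \eqref{homol}, $\{h_j,\chi_j\}=-F'$. Proposition \ref{harm}(ii) and \eqref{sums} give
\begin{equation}\label{chij}
\|F'\|_\D\leq e^{(\sigma-1)L},\qquad\sum_k\|[\chi_j]_k\|_\D\leq e^{(14\sigma-1)L}.
\end{equation}

\emph{The new perturbation.} By Proposition \ref{lie}, $\Phi_j=\Phi_{\chi_j}^1$ maps $\D_{j+1}$ into $\D_j$, and
$$(h_j+F_j)\circ\Phi_j=h_{j+1}+F_{j+1},\qquad F_{j+1}=E+\sum_{W_j(k)>L}[F_j]_k.$$
By \eqref{step}, \eqref{restrict} and \eqref{eta},
$$\|E\|_{\D_{j+1}}\leq120\,e^{\sigma L/2}e^{8\sigma L}e^{(14\sigma-1)L}e^{(\sigma-1)L}\leq e^{(24\sigma-2)L}.$$
By \eqref{decay} with $\delta=\delta_j$ and by \eqref{sums}, the remaining sum has norm at most $2e^{(2\sigma-2)L}$ on $\D_{j+1}$. Since $\sigma=1/100$, we obtain $\|F_{j+1}\|_{\D_{j+1}}\leq e^{-3L/2}$. This closes the induction.

\emph{Return to the Gevrey weight.} By \eqref{noloss} with $\delta=\psi-\eta_j$, the second bound in \eqref{chij} also holds on $\D(G_{j+1},s_j,r_je^{-\psi})$. Apply Proposition \ref{lie} on this domain. It shows that $\Phi_j$ maps $\D^*_{j+1}$ into $\D^*_j$, with
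$$|\Phi_j-\id|_*\leq e^{-L_j/2},\qquad|d\Phi_j-\id|_*\leq e^{-L_j/2}.$$
Since $\D_0^*\subset\D^\psi$, the map $\Psi=\phi^{(2)}\circ\Phi_0\circ\dots\circ\Phi_{J-1}$ has the stated properties. Finally, apply \eqref{decay} with $\delta=\delta_J$ and then \eqref{noloss} with $\delta=\psi-\eta_{J+1}$ to each harmonic of $F_J$. This gives
$$\|F_J\|_{\D_J^*}\leq\sum_{k\in\mc M}e^{\sigma L_J-W_J(k)}e^{-L_J}\leq e^{(2\sigma-1)L_J}.$$
Hence $|X_{F_J}|_*\leq16e^{(2\sigma-1)L_J}\leq s_J^{10}$ on $\D_J^*$.
\end{proof}

\section{Measure estimate}\label{sec6}
Let $\nu$ be the law of $u_S$ under $\mu_g$. We use the same letter for the law of the actions. These are independent, and the density of $I_a$ is at most $\langle a\rangle^{2d}\w_a^2\preceq\w_a^2$.

\begin{lemma}\label{measG}
We have $\nu(\mc A\setminus G_J)\preceq\e^{\sigma/2}$.
\end{lemma}
\begin{proof}
Each estimate is made on the lines parallel to one coordinate axis, and then integrated by Fubini's theorem.

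\emph{The set $G_0$.} Let $k$ be short and $b=b(k)$. On a line in the direction $b$, the function $\pa_b\Omega_k$ is affine, with slope given by \eqref{twist6}. So the first condition in \eqref{G0} fails with probability $\preceq\e^{\sigma/2}$. It holds on two half-lines, and on each of them
\begin{equation}\label{slope6}
|\Omega_k(\xi)-\Omega_k(\xi')|\geq\e^{4+\sigma/2}|\xi_b-\xi_b'|.
\end{equation}
If $m(k)=\e^2$, the second condition therefore removes a further probability at most $C\e^{\sigma/2}$.

Next, let $k\in\mc M$ with $|k|\leq N$, and let $b\in\supp k$. By \eqref{Omega}, on each line of $\mc A$ in the direction $b$,
\begin{equation}\label{slope4}
|\Omega_k(\xi)-\Omega_k(\xi')|\geq\tfrac12|\lambda|\e^2|\xi_b-\xi_b'|.
\end{equation}
If $k$ is short and $m(k)=\w_b^{-2}$, the second condition in \eqref{G0} thus fails with probability $\preceq\e^\sigma$. Summing over short $k$ gives $\nu(\mc A\setminus G_0)\preceq\e^{\sigma/2}$.

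\emph{The sets $G_{j+1}$.} Let $j<J$ and $k\in\mc K_j$, so that $|k|\leq L_*^2\leq N$. We use the alternative in Lemma \ref{count}.

If $k$ is short, take $b=b(k)$. Then $m_b\geq c$, and we combine \eqref{slope6} with \eqref{lip}. Otherwise take $b\in\supp k$ with $\psi(b)\leq3\sigma L_j/2$, and combine \eqref{slope4} with \eqref{lip} and $m_b\geq\e^2$. In both cases, the intersection of $G_j$ with a line in the direction $b$ is a union of at most two sets, on each of which
$$|k\cdot\nabla h_j(\xi)-k\cdot\nabla h_j(\xi')|\geq\e^5|\xi_b-\xi'_b|.$$
In both cases the density of $I_b$ is $\preceq e^{3\sigma L_j}$. So the condition on $k$ in \eqref{Gj} removes probability at most $\e^{-6}e^{-3\sigma L_j}$. By \eqref{sums} and $\sigma A\geq100$, we get $\nu(G_j\setminus G_{j+1})\leq e^{-\sigma L_j}$. The sum over $j$ is at most $\e$.
\end{proof}

We identify real points with $\mb C^S$. Let $\mc T=\{y\in\mb C^S\mid(|y_a|^2)_{a\in S}\in G_J\}$, and define
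\begin{equation}\label{V}
\mc V_\e=\Big\{u\in B_{\rho,\theta}(\e)\ \Big|\ \|u_{S^c}\|^2<\e^2N^{-1/2},\ \ \big((\phi^{(1)})^{-1}(u)\big)_S\in\e\Psi(\mc T)\Big\}.
\end{equation}
This set is open, because $\Psi(\mc T)$ is open.

\begin{lemma}\label{measV}
We have $\mu(\e u\notin\mc V_\e)\leq\e^{\sigma/3}+CN^{-1/2}$.
\end{lemma}
\begin{proof}
If $|y|_*,|y'|_*\leq3$ and $|y-y'|_*\leq\e$, the logarithms of the density of $\nu$ at $y$ and $y'$ differ by at most $6\e\sum_{a\in S}\langle a\rangle^{2d}\leq\sqrt\e$. Since $\Psi$ is injective and preserves volume,
$$\nu(\Psi(\mc T))\geq\nu(\mc T)-\sqrt\e.$$
Also $\Psi(\mc T)\subset\{|y|_*<2+\e\}$ and $\nu(2\leq|y|_*<2+\e)\preceq\e$. By Lemma \ref{measG}, the set $\mc B=\{|y|_*<2\}\setminus\Psi(\mc T)$ therefore has $\nu(\mc B)\preceq\e^{\sigma/2}$.

Fix $u_{S^c}$. On the convex set of those $u_S$ for which $\|u\|<1$, define
$$\Theta(u_S)=\e^{-1}\big((\phi^{(1)})^{-1}(\e u)\big)_S.$$
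By \eqref{phi1}, $\|\Theta-\id\|\leq\e$ and $\|d\Theta-\id\|\leq\e$. So $\Theta$ is injective, takes values in $\{|y|_*<2\}$, and has Jacobian at least $(1-\e)^{2D}\geq1/2$. It changes the density of $\nu$ by a factor at most $2$. Hence $\nu(\Theta^{-1}(\mc B))\leq4\nu(\mc B)$. We integrate this bound in $u_{S^c}$.

Finally, $\mb E\|u_{S^c}\|^2\leq CN^{-d}$, so $\mu_g(\|u_{S^c}\|^2\geq N^{-1/2})\leq CN^{-1/2}$. Dividing the two bounds by $\mu_g(B_{\rho,\theta}(1))$ gives the result.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec7}
Take $\mc V_\e$ from \eqref{V}, and put
$$\beta=\frac{\alpha\theta}{32C_d+32},\qquad s=s_J.$$
Lemma \ref{measV} gives \eqref{mainmeas}. Since $L_*\geq\e^{-2\beta}$ and $\frac23L_*\leq L_J\leq L_*$,
\begin{equation}\label{time}
s^{-1}\geq\exp(\e^{-\beta}),\qquad e^{-L_*}\leq s^{10}.
\end{equation}

Let $u(0)\in\mc V_\e$. By Lemma \ref{alg} and Picard iteration, \eqref{nls} has a unique local solution in $\mc G_{\rho,\theta}$, and it continues as long as its norm is at most $2\e$. We work on the largest interval about $0$, inside $|t|\leq1/s$, on which this bound holds. Put $z=(\phi^{(1)})^{-1}(u)$. By \eqref{phi1}, $\|z-u\|\leq\e^2$, so Lemma \ref{split} applies.

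\emph{High modes.} By Lemma \ref{split}, \eqref{V} and \eqref{time},
\begin{equation}\label{high}
\|z_{S^c}(t)\|^2\leq2\mc N(z(0))+2\e^2s^9\leq C\e^2N^{-1/2}.
\end{equation}

\emph{Low modes.} Let $v=z_S/\e$. Then $v(0)=\Psi(y_0)$ for some $y_0\in\mc T$, whose actions we denote by $\xi\in G_J$. Regard the function $f(t)$ of Lemma \ref{split} as given, and solve
$$\dot y=X_{h_J+F}(y)+d\Psi(y)^{-1}f(t),\qquad y(0)=y_0.$$
By uniqueness, $v(t)=\Psi(y(t))$ as long as $y(t)\in\D(G_J,s,8e^{-\psi})$. By Theorem \ref{kam}(iii), the equation has the form
$$\dot y_a=-\ii\,\pa_ah_J(I(y))\,y_a+\tilde f_a(t),\qquad|\tilde f(t)|_*\leq3s^{10},$$
with $\pa_ah_J(I(y))$ real. Since $|y_0|_*<2$, we get for $|t|\leq1/s$
\begin{equation}\label{low}
\w_a\big||y_a(t)|-|y_a(0)|\big|\leq3s^9,\qquad\w_a^2\big||y_a(t)|^2-\xi_a\big|\leq15s^9.
\end{equation}
So $y(t)$ stays in a compact subset of the domain, and $v=\Psi(y)$ on the whole interval. As $|\Psi-\id|_*\leq\e$, it follows that
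$$\sum_{a\in S}\w_a^2\big||z_a(t)|^2-|z_a(0)|^2\big|\preceq\e^3.$$
Together with \eqref{high} and $\|z-u\|\leq\e^2$, this gives
$$\sum_{a\in\Lambda}\w_a^2\big||u_a(t)|^2-|u_a(0)|^2\big|\leq C\e^2N^{-1/2}\leq\e^{2+\beta}.$$
In particular $\|u(t)\|^2\leq2\e^2$. Hence the interval is all of $|t|\leq1/s$, and \eqref{mainstab} is proved.

\emph{Quasi-periodic approximation.} Put $\omega=\nabla h_J(\xi)$ and $y^{\rm qp}_a(t)=e^{-\ii\omega_at}y_a(0)$. By \eqref{low} and $|\pa_a\pa_bh_J|\leq1$, we have $|\pa_ah_J(I(y))-\omega_a|\leq15Ds^9$. Integrating the equation for $y$ gives $|y(t)-y^{\rm qp}(t)|_*\leq s^7$. The segment joining these two points lies in the domain of $\Psi$. Therefore
$$\|z(t)-\e\Psi(y^{\rm qp}(t))\|_{\ell^1(\Lambda)}\leq2Ds^7+Ce^{-\rho N^\theta/2}\leq s^2.$$
Define $u^{\rm qp}(t)=\phi^{(1)}(\e\Psi(y^{\rm qp}(t)))$. By \eqref{phi1}, $\phi^{(1)}$ is $2$-Lipschitz on its ball in $\ell^1(\Lambda)$. This norm dominates the $L^\infty$ norm, and \eqref{mainqp} follows.\qed

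\appendix
\section{}
\begin{lemma}\label{alg}
Let $F_{2n}$ be as in \eqref{series}. The $(2n-1)$-linear map that defines $X_{F_{2n}}$ has norm at most $C^n|F_{2n}|$ on $\mc G_{\rho,\theta}$ and on $\ell^1(\Lambda)$. If one keeps only terms in which at least two of the $2n-1$ factors have index of modulus greater than $M$, the bound on $\mc G_{\rho,\theta}$ improves by a factor $e^{-cM^\theta}$.
\end{lemma}
\begin{proof}
On $\ell^1(\Lambda)$ this is Young's inequality. Let $a=\sum\pm a_i$, with $|a_1|$ maximal. By concavity, $|a|^\theta\leq|a_1|^\theta+\theta\sum_{i\geq2}|a_i|^\theta$, so $\w_a\leq\w_{a_1}\prod_{i\geq2}\w_{a_i}^\theta$. Apply Young's inequality with the factor of largest index in $\ell^2$ and the others in $\ell^1$. By the Cauchy--Schwarz inequality,
$$\sum_a\w_a^\theta|z_a|\leq C\|z\|,\qquad\sum_{|a|>M}\w_a^\theta|z_a|\leq Ce^{-(1-\theta)\rho M^\theta/2}\|z\|.$$
The number of choices of the distinguished factors is polynomial in $n$, and is absorbed in $C^n$.
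\end{proof}

The next lemma is Bourgain's \cite{Bo05b}, and was extended to all lattices in \cite{BM19}. We include the short proof.

\begin{lemma}\label{chain}
There is $C_d\geq1$, depending only on $d$, such that the following holds for $B\geq B_0(\Lambda)$. If $a_0,\dots,a_n\in\Lambda$ are distinct, and $|a_{i+1}-a_i|\leq B$ and $||a_{i+1}|^2-|a_i|^2|\leq B$ for all $i$, then $n\leq B^{C_d}$.
\end{lemma}
\begin{proof}
Let $n_r$ be the supremum of $n$ over the chains whose differences span a space of dimension at most $r$. Then $n_0=0$. Suppose that $m=n_{r-1}+1$ is finite. Take a chain with $n\geq m$ whose differences span a space $E$ of dimension $r$.

For $i\leq n-m$, the vectors $v=a_{i'}-a_i$ with $i<i'\leq i+m$ span $E$. They satisfy $|v|\leq mB$ and
$$2|a_i\cdot v|=\big||a_{i'}|^2-|a_i|^2-|v|^2\big|\leq2(mB)^2.$$
The Gram determinant of independent vectors of $\Lambda$ is at least $c(\Lambda)>0$, since their exterior product is a nonzero point of a lattice. By Cramer's rule, the orthogonal projection of $a_i$ on $E$ has length at most $C(mB)^{2d+1}$. As $a_i-a_0\in E$, the distinct points $a_0,\dots,a_{n-m}$ lie in a ball of radius $C(mB)^{2d+1}$. Hence $n_r+1\leq C(mB)^{d(2d+1)}$. Induction on $r\leq d$ ends the proof.
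\end{proof}

The last lemma is a version, for arbitrary lattices, of the non-degeneracy estimate used on the circle in \cite{BFG20,LX24}.

\begin{lemma}\label{interp}
Let $k$ be an integer vector supported in $\{a\in\Lambda\mid|a|\leq2N\}$, with $0<|k|\leq Q$. There is $b\in\Lambda\setminus\supp k$ with
$$|b|\leq C,\qquad\Big|\sum_a\frac{k_a}{|a-b|^2}\Big|\geq cN^{-2Q(d+1)},$$
where $C$ and $c$ depend only on $Q$ and $\Lambda$.
\end{lemma}
\begin{proof}
Consider the polynomial on $\mb R^d$
$$\mc P(x)=\sum_{a\in\supp k}k_a\prod_{a'\in\supp k\setminus\{a\}}|a'-x|^2.$$
It has degree at most $2Q$, and $|\mc P(a)|\geq c$ for $a\in\supp k$. Use coordinates in a basis of $\Lambda$. For each $i\leq d$, choose $2Q+1$ integers in $[0,3Q]$ that avoid the $i$-th coordinates of the points of $\supp k$. Their product is a bounded grid in $\Lambda\setminus\supp k$. Lagrange interpolation gives
$$|\mc P(a)|\leq CN^{2Qd}\max_{\rm grid}|\mc P|.$$
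So some point $b$ of the grid has $|\mc P(b)|\geq cN^{-2Qd}$. Divide by $\prod_{a\in\supp k}|a-b|^2\leq CN^{2Q}$.
\end{proof}

\end{document}
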